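\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{jthm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Te}{Teichm\"{u}ller }
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\T}{\mathcal{T}_g}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\osc}{osc}

\title[Limits of Higgs fields and Lyapunov exponents]{Limits of Higgs fields and\\ Lyapunov exponents of measured foliations}
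\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We fix a semisimple representation of a closed surface group in $\SL(n,\C)$, and follow the corresponding solutions of Hitchin's equations as the Riemann surface degenerates along a \Te ray. We show that the eigenvalues of the Higgs field converge, in mean square, to the Lyapunov exponents of the representation along the foliation that determines the ray. We then prove an analogue of Furstenberg's theorem for these exponents. If the genus is large compared with $n$, every unbounded representation with connected semisimple Zariski closure is Anosov along an open set of measured laminations of full measure. In particular, the energy of its harmonic maps grows at the largest possible rate along almost every ray.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a closed oriented surface of genus $g\geq 2$, with fundamental group $\Gamma$ and \Te space $\T$, and $\X$ is the symmetric space $\SL(n,\C)/\mathrm{SU}(n)$. We begin from the following existence theorem \cite{Don,Cor}.

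\begin{jthm}[Donaldson, Corlette]
For every semisimple representation $\rho:\Gamma\to\SL(n,\C)$ and every $X\in\T$ there is a $\rho$-equivariant harmonic map $h:\widetilde X\to\X$, unique up to the centralizer of $\rho$.
\end{jthm}

The $(1,0)$-part $\Phi$ of $dh$ is the Higgs field of a solution of Hitchin's equations. We write $E_\rho(X)$ for the energy of $h$. This paper asks what happens to $\Phi$ and $E_\rho$ when $\rho$ is fixed and $X$ leaves $\T$ along a \Te ray.

For Fuchsian $\rho$ the question has been studied by Wolf \cite{Wolf}, Minsky \cite{Min}, Gupta \cite{Gup} and Pan--Wolf \cite{PW}. Most of the domain collapses onto a geodesic lamination, and Gupta studies the rest in terms of crowned hyperbolic surfaces. He points out that this is a degeneration problem for rank two solutions in the Hitchin section. Two features of that setting are essential: the target is negatively curved, and every lamination is known in advance to be realized by geodesics in it. Neither is available for a general representation.

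Our answer in general is given in terms of Lyapunov exponents. Let $\Psi_0$ be a holomorphic quadratic differential of unit area, with canonical coordinates $x+iy$. The surface $X_t$ on its \Te ray has the coordinate $z_t=x+ie^{2t}y$. Let $\widehat S$ be the double cover of $S$ on which the horizontal foliation is oriented. The holonomy of $\rho$ along the horizontal leaves has Lyapunov exponents $\chi=(\chi_1\geq\dots\geq\chi_n)$, which are functions on $\widehat S$ (see \S3). Integrals over $\widehat S$ are taken for the area measure of $\Psi_0$, normalized to have mass one.

\begin{thm}[Spectral limits]\label{thm1}
Let $\rho:\Gamma\to\SL(n,\C)$ be any semisimple representation, and let $X_t$ be any \Te ray. Write the eigenvalues of the Higgs field on $X_t$ as $\frac12\eta_{t,j}\,dz_t$, in order of decreasing real part. Then
\[
\lim_{t\to\infty}e^{-2t}E_\rho(X_t)=\frac12\int_{\widehat S}|\chi|^2,
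\qquad
\lim_{t\to\infty}\int_{\widehat S}\sum_j|\eta_{t,j}-\chi_j|^2=0 .
\]
\end{thm}

\textit{Remarks.} (i) No subsequence is taken, and nothing is assumed about the foliation. If the horizontal flow on $\widehat S$ is ergodic then $\chi$ is constant, and the spectral curve is asymptotic to the union of the graphs of the forms $\frac12\chi_j\,dz_t$. The statement is in mean square, so it says nothing about a neighborhood of fixed size of the zeroes, which is the subject of \cite{Gup}.

(ii) For a Jenkins--Strebel differential, $\chi$ is given on each cylinder by the moduli of the eigenvalues of the core curve. For earlier work on pinching curves see \cite{Wolf,Swo,Sle}.

(iii) The Hitchin WKB problem \cite{KNPS,Moc} goes in the opposite direction. There the Riemann surface is fixed, and the eigenvalues of a large Higgs field determine the growth of the holonomy.\\

Theorem \ref{thm1} detects the leading term only if $\chi\neq0$. For products of independent random matrices, non-vanishing is Furstenberg's theorem \cite{Fur}. A foliation has zero entropy, and it sees only simple paths on $S$. A representation that is not discrete, or not faithful, can therefore cancel along it in a systematic way. Our second and main result is that this almost never happens.

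We say that $\rho$ is \emph{Anosov along} a lamination if, in some linear representation of its Zariski closure, the ratio of the two largest singular values of the holonomy grows exponentially along the leaves, uniformly (Definition \ref{anosov}).

\begin{thm}[Non-vanishing]\label{thm2}
For each $n$ there is $g_0(n)$ with the following property. Let $g\geq g_0(n)$, and let $\rho:\Gamma\to\SL(n,\C)$ be any representation whose image is unbounded and has connected semisimple Zariski closure. Then $\rho$ is Anosov along every lamination in an open subset of $\ML$ of full Thurston measure.

Consequently, along almost every \Te ray one has $\chi\neq0$ almost everywhere, and $e^{-2t}E_\rho(X_t)$ has a positive limit.
\end{thm}

\textit{Remarks.} (i) The theorem applies, for example, to every Zariski dense representation in $\SL(n,\mathbb R)$, $\mathrm{Sp}(2m,\mathbb R)$ or $\mathrm{SU}(p,q)$ with $pq\neq0$. The image may be dense, and the kernel may be large.

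(ii) The constants in the Anosov condition are locally uniform on the open set. By the equidistribution of simple closed geodesics \cite{Mir}, for each $\epsilon>0$ there is then $c>0$ such that, asymptotically, all but a proportion $\epsilon$ of them have translation length in $\X$ at least $c$ times their hyperbolic length.

(iii) A condition relating genus and rank is to be expected. In every genus there are representations of large rank with infinite image in which all simple loops have finite order \cite{KS}, and these are Anosov along no open set of laminations. Our $g_0(n)$ is very large and is surely not optimal. We do not prove that the exponents are distinct.\\

Representations that are Anosov along a given lamination are studied in \cite{Wang,MMMZ}. In rank two, the pants decompositions of Gallo--Kapovich--Marden \cite{GKM} provide some laminations of this kind, and Biswas--Gupta--Mj--Whang \cite{BGMW} classified the bounded orbits of the mapping class group $\Mod$. The closest work that we know is that of Ghazouani and Martin-Baillon \cite{GMB}, on Lyapunov exponents of $\SL(2,\mathbb R)$-characters of the punctured torus, and that of Cantat, Dupont and Martin-Baillon \cite{CDM}, on random orbits for the four-punctured sphere. We know of no published result like Theorem \ref{thm2} for arbitrary representations of higher rank.

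The proof of Theorem \ref{thm2} renormalizes $\rho$ by mapping classes along a typical ray. In rank two, the traces of simple loops generate all traces. The main new tool is a substitute for this fact in any rank: in large genus, the matrix of a short word is close to a linear combination of matrices of \emph{simple} loops, with small coefficients (Lemma \ref{simple}). We deduce that a representation which is large, and not too close to a reducible one, is Anosov along an open set of definite measure. Harmonic maps then show that the renormalized representations grow exponentially on average, and this growth outruns their approach to the reducible locus.

Several ideas are borrowed. The growth estimate adapts Forni's method for the Hodge norm \cite{For}, using the second variation of energy due to Toledo \cite{Tol} and Kim--Wan--Zhang \cite{KWZ}. Lemma \ref{nonconst} adapts an argument of Landesman--Litt \cite{LL}. The use of redundant handles in large genus is in the spirit of Dunfield--Thurston \cite{DT}, and the passage from Dehn twists to twist flows follows Goldman--Xia \cite{GX}.

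\section{Preliminaries}

We fix a basepoint $X_*\in\T$, and give $S$ its hyperbolic metric. Constants $C$ and $c$ are positive, may change from line to line, and may depend on $g$ and $n$ unless we say otherwise.

\subsection{Equivariant harmonic maps}

We identify the tangent space of $\X$ at the basepoint $o$ with the traceless Hermitian matrices, so that $A$ is the velocity of $\exp(tA)o$ and $|A|^2=\tr A^2$. Let $\kappa(A)$ be the list of eigenvalues of $A$, and let $\kappa(o,Bo)$ be the list of logarithms of the singular values of $B$, both in decreasing order. We extend $\kappa$ invariantly to all tangent vectors and all pairs of points. Then $|\kappa(x,y)|=d(x,y)$.

If $a\in\mathbb R^n$ has decreasing entries, then $\langle a,\kappa(o,Bo)\rangle$ is a non-negative combination of the numbers $\log\|\wedge^kB\|$. So it obeys the triangle inequality, and for any path $\alpha$ in $\X$ we have
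\begin{equation}\label{tri}
\langle a,\kappa(\alpha(0),\alpha(T))\rangle\leq\int_0^T\langle a,\kappa(\alpha'(t))\rangle\,dt .
\end{equation}
The translation length $\ell_\rho(\gamma)$ is the Euclidean norm of the list of logarithms of the moduli of the eigenvalues of $\rho(\gamma)$.

The energy of an equivariant map $f$ is $\frac12\int_X|df|^2$, and the harmonic map $h$ minimizes it. The Higgs field $\Phi=h_z\,dz$ is a holomorphic section of $\End_0(\mathcal V)\otimes K_X$, where $\mathcal V$ is a holomorphic structure on the bundle defined by $\rho$. The Higgs bundle $(\End_0\mathcal V,\mathrm{ad}\,\Phi)$ is polystable of degree zero, and $\Phi=0$ exactly when $\rho$ is unitary.

Suppose that $\rho$ is not unitary. Then $\log E_\rho$ is $2$-Lipschitz for the \Te metric, and $E_\rho(\phi X)=E_{\rho\circ\phi}(X)$ for $\phi\in\Mod$. Testing extremal length against the conformal metric $|dh|$ gives
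\begin{equation}\label{ext}
2E_\rho(X)\geq\ell_\rho(\gamma)^2/\Ext_X(\gamma).
\end{equation}

\subsection{Variation of the energy}

\begin{lem}[\cite{Tol,KWZ,Tos}]\label{levi}
Let $\rho$ be semisimple and not unitary. Then $E_\rho$ is smooth, and $1/E_\rho$ is plurisuperharmonic on $\T$. If the Levi form of $E_\rho$ vanishes on the class of a smooth Beltrami differential $\mu$, then there is a smooth section $\xi$ of $\End_0\mathcal V$ with $\bar\partial\xi=\mu\Phi$ and $[\Phi,\xi]=0$.
\end{lem}

Some of these references treat non-equivariant maps, so we recall the formulas, which are the same in both settings. Along the disk of Beltrami differentials $\tau\mu$, put $\xi=\partial_\tau h$ and $P=\nabla_{\bar z}\xi-\mu h_z$ at $\tau=0$. Then
\[
E=2\|h_z\|^2,\qquad \partial_\tau E=2\int\tr(Ph_z),\qquad
\partial_\tau\partial_{\bar\tau}E=4\|P\|^2+4\|[h_z,\xi]\|^2 .
\]
The Cauchy--Schwarz inequality gives $E\,\partial_\tau\partial_{\bar\tau}E\geq2|\partial_\tau E|^2$, and both assertions follow.

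\begin{lem}\label{nonconst}
If $g\geq n^2$, and $\rho$ is semisimple and not unitary, then $E_\rho$ is not constant.
\end{lem}

\begin{proof}
Suppose that it is constant. Let $Z\subset\End_0\mathcal V$ be the kernel sheaf of $\mathrm{ad}\,\Phi$. It is a subbundle, and by polystability all its subsheaves have degree at most zero. The image of $\Phi:K_X^{-1}\to Z$ lies in a line subbundle $L$, of degree $-d$ with $0\leq d\leq2g-2$.

By Lemma \ref{levi}, the map $H^1(K_X^{-1})\to H^1(Z)$ is zero. Since $H^1(K_X^{-1})\to H^1(L)$ is onto, the map $H^1(L)\to H^1(Z)$ is zero too. Hence
\[
h^0(Z/L)\geq h^1(L)\geq d+g-1 .
\]
Subsheaves of $Z/L$ have degree at most $d$. So its Harder--Narasimhan quotients of non-negative slope have slope at most $2g-2$ and total degree at most $d$. Clifford's theorem for semistable bundles \cite{BGN} bounds $h^0$ of each of them by its rank plus half its degree. Therefore $d+g-1\leq d/2+n^2-2$, which contradicts $g\geq n^2$.
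\end{proof}

\subsection{The size of a representation}\label{gens}

We picture $S$ as a disk $D_0$ containing the basepoint, with $g$ one-holed tori (the \emph{handles}) attached along consecutive intervals of $\partial D_0$, and the result capped by a disk. In each handle we choose two disjoint simple arcs that generate its fundamental group, with ends on the attaching interval. We orient each from its earlier end to its later end. These $2g$ elements are the \emph{generators} of $\Gamma$. A word in them is \emph{positive} if it contains no inverses.

\begin{defn}
The \emph{size} $s(\rho)$ is the infimum, over the conjugates of $\rho$, of $\max_a\log\|\rho(a)\|$, where $a$ runs over the generators.
\end{defn}

Geodesic coning over a triangulation gives an equivariant map with Lipschitz constant at most $Cs(\rho)$. Conversely, by the Bochner formula the harmonic map on $X_*$ has Lipschitz constant at most $CE_\rho(X_*)^{1/2}$. Thus, for semisimple $\rho$,
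\begin{equation}\label{size}
c\,s(\rho)^2\leq E_\rho(X_*)\leq C\,s(\rho)^2 .
\end{equation}
The same Lipschitz bound gives a compactness property. \emph{A sequence of semisimple representations of bounded size has a subsequence whose energy functions converge pointwise to $E_{\rho'}$, with $\rho'$ semisimple.} Indeed, we may assume that the characters converge. On any $X$, the harmonic maps subconverge smoothly once they are normalized at a point. The limit is equivariant under a representation that admits a harmonic map. This representation is semisimple, so it is determined by the limiting character.

Bochi's inequality \cite{Boc} bounds the joint spectral radius of a set of matrices by the spectral radii of short products. Combined with John's ellipsoid theorem and Newton's identities, it gives constants $L_n$ and $C_n$, depending \emph{only on $n$}, such that
\begin{equation}\label{bochi}
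s(\rho)\leq C_n+\max\{\log^+|\tr\rho(w)| : w\text{ positive},\ 1\leq|w|\leq L_n\}.
\end{equation}

To measure the distance from the reducible representations, put
\[
D(\rho)=\max\big|\det\big(\tr\rho(v_iw_j)\big)_{1\leq i,j\leq n^2}\big| ,
\]
where the $v_i$ and $w_j$ run over the positive words of length at most $n^2$, including the empty word. By Burnside's theorem, $D(\rho)\neq0$ exactly when $\rho$ is irreducible.

\begin{lem}\label{change}
There is $C_0$ such that, if $\rho$ is irreducible and $\psi\in\Mod$ moves $X_*$ by at most $d\geq1$, then
\[
1+s(\rho\circ\psi)\leq e^{C_0d}(1+s(\rho)),\qquad
\log\frac{D(\rho)}{D(\rho\circ\psi)}\leq e^{C_0d}(1+s(\rho)).
\]
\end{lem}

\begin{proof}
A $K$-quasiconformal homeomorphism of $\mathbb H^2$ is a $(K,K\log4)$-quasi-isometry \cite{EMM}. So $\psi$ and $\psi^{-1}$ are represented by automorphisms that send generators to words of length at most $Ce^{2d}$. This gives the first inequality.

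By \cite{Pro,Raz}, a product of more than $n^2$ matrices of order $n$ is a linear combination of shorter products, with coefficients that are universal polynomials in traces. Inverses are removed by the Cayley--Hamilton theorem. By induction, for any representation $\sigma$ and any word $w$ of length $l$, the matrix $\sigma(w)$ is a combination of the positive words of length at most $n^2$, with coefficients bounded by $e^{Cl(1+s(\sigma))}$. The determinants defining $D$ are multilinear in the matrices of the $v_i$ and $w_j$. Hence
\[
D(\sigma\circ\psi^{-1})\leq\exp\big(Ce^{2d}(1+s(\sigma))\big)\,D(\sigma).
\]
Now take $\sigma=\rho\circ\psi$ and use the first inequality.
\end{proof}

\subsection{Laminations and Dehn twists}

Fix a bounded fundamental domain in $\widetilde S$ and a point $p_0$ in it. For $p\in\widetilde S$, let $w_p\in\Gamma$ be the element whose translate of the domain contains $p$. We write $\sigma_1\geq\sigma_2$ for the two largest singular values of a matrix.

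\begin{defn}\label{anosov}
We say that $\rho$ is \emph{Anosov along} $\lambda\in\ML$ if there are $c>0$ and an algebraic representation $V$ of the Zariski closure of $\rho(\Gamma)$ such that
\[
\frac{\sigma_1}{\sigma_2}\big(\rho(w_p^{-1}w_{p'})|_V\big)\geq c\,e^{c\,d(p,p')}
\]
whenever $p$ and $p'$ lie on a common leaf of the lift of $\lambda$. We let $\mathcal O_\rho$ be the union of the open cones in $\ML$ on which this holds with a common $V$ and $c$.
\end{defn}

Note that $\phi(\mathcal O_{\rho\circ\phi})=\mathcal O_\rho$. In the next lemma we identify a simple closed geodesic $\gamma$ with an element of $\Gamma$ with axis $\tilde\gamma$, and we write $T_\gamma$ for its Dehn twist.

\begin{lem}\label{code}
There are a non-empty open cone $W_\gamma\subset\ML$, a finite set $H_\gamma\subset\Gamma$ and an integer $r_\gamma\geq1$ with the following properties.
\begin{itemize}
\item[(a)] For $h\in H_\gamma$, the axes $\tilde\gamma$ and $h\tilde\gamma$ are distinct. They are joined by a lift of a simple arc that meets $\gamma$ only at its ends.
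\item[(b)] For $\lambda\in W_\gamma$ and $m\geq1$, every oriented leaf of the lift of $T_\gamma^m\lambda$ follows, in order, a sequence of points $w_jp_0$, at a distance bounded in terms of $\gamma$ and $m$. Here
\[
w_{j+1}=w_j\gamma^{\epsilon_jm}h_j,\qquad h_j\in H_\gamma,\quad\epsilon_j=\pm1,
\]
and at most $r_\gamma$ consecutive signs $\epsilon_j$ equal $-1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\lambda_0$ be a minimal measured lamination whose complementary regions are ideal triangles. It is not orientable, so the geodesic flow on its set of unit tangent vectors is minimal. Hence there is $l$ such that every oriented leaf segment of length $l$ crosses $\gamma$ in both directions. Since $\lambda_0$ is maximal, measured laminations near $\lambda_0$ are also near it in the Hausdorff topology. So the same holds on an open cone $W_\gamma$ around $\lambda_0$.

A leaf of $\lambda\in W_\gamma$ crosses successive lifts $v_j\tilde\gamma$. Choose $v_j$ so that $v_jp_0$ is at bounded distance from the crossing. The elements $h_j=v_j^{-1}v_{j+1}$ then range over a finite set $H_\gamma$ satisfying (a). The homeomorphism $T_\gamma^m$ inserts $\gamma^{\pm m}$ at each crossing, with the sign given by the direction of the crossing. Its lift is a quasi-isometry, which proves (b).
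\end{proof}

\section{\Te rays and their Lyapunov exponents}

Let $\Psi_0$, $X_t$ and $\widehat S$ be as in the introduction. The horizontal flow $p\mapsto p_T$ on $\widehat S$ is defined almost everywhere and preserves area. We use the same notation for its lift to the universal cover of $S$.

\begin{defn}
Let $f:\widetilde S\to\X$ be continuous and $\rho$-equivariant. The \emph{Lyapunov exponents} of $\rho$ along the ray are the entries of
\[
\chi(p)=\lim_{T\to\infty}\frac1T\,\kappa\big(f(p),f(p_T)\big).
\]
\end{defn}

By the subadditive ergodic theorem, the limit exists almost everywhere and in $L^2$. It is bounded, invariant under the flow, and independent of $f$.

The non-singular horizontal leaves are uniform quasi-geodesics that follow the leaves of the corresponding lamination $\lambda$. If $\rho$ is Anosov along $\lambda$, then $|\chi|$ is therefore bounded away from zero. So the last sentence of Theorem \ref{thm2} follows from the rest of that theorem and Theorem \ref{thm1}.

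\subsection*{The space of rays}

The bundle $\Q$ of unit area quadratic differentials over $\T$ is homeomorphic to the set of pairs $q=(\lambda,\nu)$ of measured laminations that fill $S$ and have $i(\lambda,\nu)=1$ \cite{GM}. Here $\lambda$ is horizontal and $\nu$ is vertical. The ray of $q$ is the projection of the orbit $g_tq=(e^t\lambda,e^{-t}\nu)$.

For fixed $\nu$, let $\m_\nu$ be the measure on the slice $\{(\lambda,\nu)\in\Q\}$ that gives a set of laminations $\lambda$ the Thurston measure of the cone joining it to $0$. Integrating $\m_\nu$ against Thurston measure in $\nu$ gives the Masur--Veech measure $\m$. It is invariant under $\Mod$ and $\SL(2,\mathbb R)$, and it is finite on $\Q/\Mod$. Almost every lamination is maximal and uniquely ergodic \cite{Mas82,Vee}.

Call a subset of $\Q$ \emph{bounded} if it is measurable and relatively compact. The invariance and finiteness of $\m$ have the following consequence. If $A$ is bounded and $\delta>0$, then there is a compact $K\subset\Q$, which may be chosen inside any set of full measure, such that
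\begin{equation}\label{tight}
\m\{q\in A : g_tq\notin\Mod\cdot K\}\leq\delta\quad\text{for all }t.
\end{equation}

The next lemma is a form of the Hopf argument. It says that $g_tA$ is nearly a union of slices when $t$ is large.

\begin{lem}\label{hopf}
Let $A,B,K\subset\Q$ be bounded, let $\eta>0$, and let $\Lambda\subset\Mod$. For each $\phi\in\Lambda$ let $B_\phi\subset B$ be a measurable set with $\m_\nu(B_\phi)\geq\eta$ whenever $(\lambda,\nu)\in K$. Then, as $t\to\infty$,
\[
\m\Big\{q\in A: g_tq\in\bigcup_{\phi\in\Lambda}\phi K\Big\}\leq
C\,\m\Big\{q\in A: g_tq\in\bigcup_{\phi\in\Lambda}\phi B_\phi\Big\}+o(1),
\]
with $C$ independent of $t$.
\end{lem}

\begin{proof}
On the pairs $((\lambda,\nu),(\lambda',\nu))\in K\times B_\phi$ consider the measure $d\m_\nu(\lambda)\,d\m_\nu(\lambda')\,d\nu$. Push it forward by $g_{-t}\phi$ in both factors, and sum over $\Lambda$. This gives a measure $\omega_t$ on pairs $(q,q')$. Since $\Mod$ acts properly, both marginals are at most $C\m$. The first is at least $\eta\m$ on $g_{-t}\bigcup\phi K$, and the second is carried by $g_{-t}\bigcup\phi B_\phi$. So it suffices to show that $\omega_t\{q\in A,\ q'\notin A\}\to0$.

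The pairs $q=(\lambda,\nu)$ and $q'=(\lambda',\nu)$ that carry $\omega_t$ satisfy $i(\lambda,\lambda')\leq Ce^{-2t}$. Fix $q$ with $\lambda$ maximal and uniquely ergodic. As $t\to\infty$, any projective limit of such $\lambda'$ has zero intersection with $\lambda$, so it is a multiple of $\lambda$. Since $i(\lambda',\nu)=1=i(\lambda,\nu)$, it follows that $q'\to q$.

Let $F$ be continuous with compact support. By dominated convergence, the integral of $|F(q)-F(q')|$ over $\{q\in A\}$ against $\omega_t$ tends to zero. Hence
\[
\limsup_{t\to\infty}\omega_t\{q\in A,\ q'\notin A\}\leq2C\|F-1_A\|_{L^1(\m)},
\]
and the right side can be made arbitrarily small.
\end{proof}

\section{Proof of Theorem \ref{thm1}: Spectral limits}

In the coordinates of $\Psi_0$ we have
\begin{equation}\label{en}
e^{-2t}E_\rho(X_t)=\inf_f\ \frac12\int_S\big(|f_x|^2+e^{-4t}|f_y|^2\big)\,dx\,dy ,
\end{equation}
where $f$ runs over the continuous equivariant maps of finite energy. The right side decreases to $\inf_f\frac12\int|f_x|^2$. We first compute this infimum, and then show that nearly minimizing maps have nearly the right eigenvalues.

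\subsection{Step 1: The lower bound}

Apply \eqref{tri} to the image of the leaf segment from $p$ to $p_T$, with $a=\chi(p)$. Integrate over $p$, divide by $T$, and let $T\to\infty$. As $\chi$ is invariant under the flow, we get $\int|\chi|^2\leq\int\langle\chi,\kappa(f_x)\rangle$. Since $|\kappa(f_x)|=|f_x|$, this implies
\begin{equation}\label{stab}
\int_{\widehat S}|\kappa(f_x)-\chi|^2\leq\int_{\widehat S}|f_x|^2-\int_{\widehat S}|\chi|^2 .
\end{equation}
In particular $\int|f_x|^2\geq\int|\chi|^2$.

\subsection{Step 2: Averaging along leaves}

Fix an equivariant map $f$ that is $l$-Lipschitz for the metric of $\Psi_0$, and fix $T>0$. Let $Z_T\subset S$ be the set of points whose horizontal segment of radius $T$ meets a zero. It is a finite union of horizontal segments. Away from the lift of $Z_T$, let $F(p)$ be the barycenter of the image under $f$ of the uniform probability measure on $[p_{-T},p_T]$.

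In a CAT(0) space the barycenter is $1$-Lipschitz for the $L^1$-Wasserstein distance \cite{Stu}. So $F$ is equivariant and locally $l$-Lipschitz, and $d(F,f)\leq lT$. Sliding $p$ horizontally by $\epsilon$ only transfers the mass $\epsilon/2T$ from one end of the segment to the other. Hence
\[
|F_x(p)|\leq\frac{d(f(p_{-T}),f(p_T))}{2T},
\]
and the right side tends to $|\chi|$ in $L^2$ as $T\to\infty$.

It remains to repair the discontinuity along $Z_T$. Let $d_\delta$ be the distance to $Z_T$ in the metric $dx^2+\delta^{-2}dy^2$, and put $\zeta=\min(1,\max(0,2-d_\delta))$. Then $\zeta=1$ near $Z_T$, we have $|\zeta_x|\leq1$, and the $\Psi_0$-area of the support of $\zeta$ tends to zero with $\delta$. Let $F'(p)$ be the point that lies a fraction $\zeta(p)$ of the way along the geodesic from $F(p)$ to $f(p)$. The map $F'$ is Lipschitz and equivariant. It equals $F$ off the support of $\zeta$, and on that support $|F'_x|\leq l(1+T)$ by convexity of distance.

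Letting $\delta\to0$ and then $T\to\infty$ shows that $\inf_f\int|f_x|^2\leq\int|\chi|^2$. With Step 1, this proves the formula for the energy.

\subsection{Step 3: The eigenvalues}

Let $h_t$ be the harmonic map on $X_t$, and put $A_t=(h_t)_x$ and $B_t=e^{-2t}(h_t)_y$. These are Hermitian, and the Higgs field is $\frac12(A_t-iB_t)\,dz_t$. By \eqref{en} and the formula just proved, $\int(|A_t|^2+|B_t|^2)\to\int|\chi|^2$. It then follows from \eqref{stab} that $B_t\to0$ and $\kappa(A_t)\to\chi$ in $L^2$.

Eigenvalues are uniformly continuous on bounded sets of matrices, so $\eta_{t,j}\to\chi_j$ in measure. Moreover $\sum_j|\eta_{t,j}|^2\leq|A_t|^2+|B_t|^2$, and the right side converges in $L^1$. So the convergence holds in $L^2$, and Theorem \ref{thm1} is proved.

\section{Proof of Theorem \ref{thm2}: Non-vanishing}

The Zariski closure of $\rho(\Gamma)$ is isogenous to a product of adjoint simple groups, and the projection of $\rho$ to one of them, say $G$, is unbounded. It suffices to prove the theorem for this projection, and only finitely many groups $G$ occur for a given $n$. So we change notation. From now on $G$ is a complex adjoint simple group with Lie algebra $\g$ of dimension $n$, and we regard it as a subgroup of $\SL(\g)=\SL(n,\C)$. ``Irreducible'' means irreducible on $\g$. A Zariski dense representation is irreducible. Conversely, an irreducible representation with infinite image is Zariski dense, since the Lie algebra of its Zariski closure is an invariant subspace.

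The symmetric space of $G$ is a convex subspace of $\X$. Projecting to it shows that any $\sigma\in\Hom(\Gamma,G)$ can be conjugated \emph{in $G$} so that the generators have norm at most $e^{C(1+s(\sigma))}$. In particular, each regular function $F$ on the character variety $\mathfrak X=\Hom(\Gamma,G)/\!\!/G$ satisfies $|F(\sigma)|\leq e^{C_F(1+s(\sigma))}$.

The argument has five steps. Each lower bound on the genus that it uses depends only on $G$.

\begin{itemize}
\item[\textit{Step 1.}] Simple loops control the size of a representation, and the polynomial identities of bounded degree that it satisfies.
\item[\textit{Step 2.}] A proper invariant subvariety of a component of $\mathfrak X$ contains only finitely many irreducible characters.
\item[\textit{Step 3.}] If $s(\sigma)$ is large and $\log(1/D(\sigma))\leq Ms(\sigma)$, then $\mathcal O_\sigma$ contains one of finitely many open cones.
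\item[\textit{Step 4.}] On average over rays, $\log E_\rho$ grows linearly.
\item[\textit{Step 5.}] This growth forces the hypothesis of Step 3 to hold for a definite fraction of the time. By Lemma \ref{hopf}, the complement of $\mathcal O_\rho$ is then a null set.
\end{itemize}

\subsection{Step 1: Simple loops in large genus}

Call an element of $\Gamma$ \emph{simple} if it is freely homotopic to a non-separating simple closed curve.

\begin{lem}\label{simple}
Given $N,L\geq1$ and $0<\epsilon<1$, there are $g_1$ and $C$, depending only on these, with the following property. For $g\geq g_1$ there are $s_0$ and a finite set $\mathcal W$ of simple elements such that the following holds. Let $\sigma:\Gamma\to\SL(N,\C)$ be a representation, and let $s\geq s_0$ satisfy $\|\sigma(a)\|\leq e^s$ for all generators $a$. Let $e^\ell$ be the largest spectral radius of a generator. Then for every positive word $w$ with $1\leq|w|\leq L$ we can write
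\[
\sigma(w)=\sum_{v\in\mathcal W}c_v\,\sigma(v)+R,\qquad
\sum|c_v|\leq e^{\epsilon s+C\ell},\qquad\|R\|\leq e^{-s}.
\]
\end{lem}

\begin{proof}
We use some spare handles to remove the self-crossings of $w$. This changes its holonomy, and we use further handles to cancel the change. An \emph{interval} is a set of consecutive handles. A positive word is \emph{increasing} if its letters come from distinct handles, in increasing order. By our choice of orientations, an increasing word in an interval is represented by a simple arc, running through those handles and a thin strip of $D_0$ beside them.

\smallskip
\textit{Removing the crossings.} Write $w=z_1\cdots z_k$ with $k\leq L$. Let $I_0,I_1,\dots,I_k$ be disjoint intervals that avoid the letters of $w$, where $I_0$ has $2L$ handles. Let $\Sigma$ be the union of $D_0$ and the handles of $I_0$, with the strips beside $I_1,\dots,I_k$ removed. Draw the letters $z_j$ as disjoint arcs in their handles, using parallel copies for repeated letters.

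We want to join the end of $z_j$ to the start of the strip of $I_j$, and the end of that strip to the start of $z_{j+1}$, with indices modulo $k$. This is a pairing of $4k$ points of $\partial\Sigma$. Any such pairing is realized by disjoint arcs in $\Sigma$ with connected complement. To see this, attach a band to a collar of $\partial\Sigma$ for each pair, and glue one connected planar surface to all the inner boundary circles. The result has genus at most $2k\leq2L$, and adding handles makes it homeomorphic to $\Sigma$.

It follows that there are $u_j,u_j'\in\pi_1(\Sigma)$ such that
\begin{equation}\label{route}
z_1\,u_1\beta_1u_1'\,z_2\,u_2\beta_2u_2'\cdots z_k\,u_k\beta_ku_k'
\end{equation}
is simple for \emph{every} choice of increasing words $\beta_j$ in $I_j$, possibly empty. There are only finitely many pairings, so the lengths of $u_j$ and $u_j'$ are bounded in terms of $L$.

Substituting $u_j^{-1}u_j'^{-1}$ for $\beta_j$ turns \eqref{route} into $w$. By the Cayley--Hamilton theorem, $\sigma(u_j^{-1}u_j'^{-1})$ is a linear combination of positive words in $I_0$ of length at most $p$, with coefficients whose moduli sum to at most $e^{C(1+\ell)}$. Here $p$ and $C$ depend only on $N$ and $L$.

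\smallskip
\textit{Finding redundant handles.} Put $b=pL+1$ and $\delta=\epsilon/(3pL)$. Let $K$ be a large constant, depending only on $N$ and $L$. For an interval $I$, define a Hermitian form on $N\times N$ matrices by
\[
Q_I(Y)=e^{-2Ks}|Y|^2+\sum_{a\in I}|\langle Y,\sigma(a)\rangle|^2,
\]
where $a$ runs over the generators in $I$. For $s\geq s_0(g)$, the numbers $\log\det Q_I$ all lie in an interval of length $N^2(2K+3)s$. Fix an integer $d>N^2(2K+3)/(2\delta)$.

If $g$ is large in terms of $L$, $b$ and $d$, there is an interval of $2Lb^d$ handles that avoids the letters of $w$. Divide it into $b$ equal parts. If passing to one of the parts lowers $\log\det Q$ by more than $2\delta s$, pass to that part and repeat. This happens fewer than $d$ times. We end with an interval $I$ whose $b$ parts $J$ have at least $2L$ handles each, and satisfy $\det Q_I\leq e^{2\delta s}\det Q_J$.

Since $Q_J\leq Q_I$, it follows that $Q_I\leq e^{2\delta s}Q_J$. By duality, for each generator $a\in I$ and each part $J$ we can write
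\begin{equation}\label{red}
\sigma(a)=\sum_{a'\in J}c_{a'}\sigma(a')+R_a,
\end{equation}
with $\sum|c_{a'}|^2\leq e^{2\delta s}$ and $\|R_a\|\leq e^{(\delta-K)s}$. Enlarging $s_0$, we have $\sum|c_{a'}|\leq e^{2\delta s}$.

\smallskip
\textit{Cancelling.} Choose $I_0$ inside the first part of $I$. Group the other $pL$ parts into intervals $I_1,\dots,I_L$, each made of $p$ consecutive parts. In every positive word that appears in $\sigma(u_j^{-1}u_j'^{-1})$, replace the $i$-th letter by the sum in \eqref{red}, taking for $J$ the $i$-th part of $I_j$. This produces increasing words in $I_j$.

Multiplying out expresses $\sigma(w)$, up to an error, as a combination of simple elements \eqref{route} of bounded length. The moduli of the coefficients sum to at most $e^{2pL\delta s+CL(1+\ell)}$, which gives the required bound when $s_0$ is large. Since $\ell\leq s$, the error is at most $e^{(C'-K)s}$, where $C'$ depends only on $N$ and $L$. We take $K=C'+1$.
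\end{proof}

\begin{cor}\label{lengths}
If $g$ is large in terms of $n$, there is a finite set $\mathcal C$ of simple elements such that every $\sigma:\Gamma\to\SL(n,\C)$ satisfies
\[
s(\sigma)\leq C\big(1+\max_{\gamma\in\mathcal C}\ell_\sigma(\gamma)\big).
\]
\end{cor}

\begin{proof}
Apply the lemma with $L=L_n$ and $\epsilon=\frac12$, and let $\mathcal C$ consist of $\mathcal W$ and the generators. We may assume that $s=s(\sigma)+1$ is at least $s_0$. After conjugating $\sigma$, the lemma bounds the logarithms of the traces in \eqref{bochi} by $\frac12s+C(1+\max_{\mathcal C}\ell_\sigma)$. The term $\frac12s$ is absorbed in the left side of \eqref{bochi}.
\end{proof}

\begin{cor}\label{ident}
Let $P$ be a regular function on a perfect linear algebraic group $H$, and let $g$ be large in terms of $H$ and $P$. If $\sigma:\Gamma\to H$ is a representation and $P\circ\sigma$ vanishes on all simple elements, then $P$ vanishes on the Zariski closure of $\sigma(\Gamma)$.
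\end{cor}

\begin{proof}
The function $P$ is a matrix coefficient of a representation $H\to\SL(N,\C)$. Compose $\sigma$ with it, and apply the lemma with $L=N^2$. Letting $s\to\infty$ shows that the positive words of length between $1$ and $N^2$ lie in the linear span of $\sigma(\mathcal W)$. These words span the algebra generated by $\sigma(\Gamma)$.
\end{proof}

\subsection{Step 2: Invariant subvarieties}

\begin{prop}\label{subvar}
Let $g$ be large in terms of $G$. Let $Y\subset\mathfrak X$ be an irreducible closed subvariety of positive dimension that is invariant under a subgroup of finite index in $\Mod$. If $Y$ contains an irreducible representation, then $Y$ is a component of $\mathfrak X$.
\end{prop}

\begin{proof}
At an irreducible $\sigma$ the variety $\mathfrak X$ is smooth. Its tangent space $H^1(\Gamma,\g)$ carries the symplectic form defined by the Killing form $B$ \cite{Gol}. By avoiding countably many nowhere dense subsets of $Y$, we can choose a smooth point $\sigma$ of $Y$ with two properties. First, $\sigma$ is irreducible and has infinite image, so it is Zariski dense. Second, whenever $\sigma(\gamma)$ is regular semisimple and a character of its maximal torus takes the value $1$ on it, this remains true near $\sigma$ in $Y$.

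Suppose that $Y$ is not a component. Then there are non-zero classes $u\in T_\sigma Y$ and $v\in(T_\sigma Y)^\perp$, which we represent by cocycles. For regular semisimple $A\in G$, let $\pr_A$ be the projection of $\g$ onto the Cartan subalgebra fixed by $A$, along the root spaces.

\smallskip
\textit{Claim. If $\gamma$ is simple and $A=\sigma(\gamma)$ is regular semisimple, then}
\[
B\big(\pr_Au(\gamma),\pr_Av(\gamma)\big)=0 .
\]

Let $\mathfrak h$ be the Lie algebra of the Zariski closure of the group generated by $A$. It is the common kernel of the characters that are trivial on $A$. The vector $\pr_Au(\gamma)$ is the derivative of the conjugacy class of $A$ in the direction $u$. By the second property of $\sigma$, it lies in $\mathfrak h$.

Twisting $\sigma$ along $\gamma$ by elements of the maximal torus of $A$ defines a morphism from that torus to $\mathfrak X$. It sends $A^k$ to the image of $\sigma$ under the $k$-th power of a Dehn twist. This lies in $Y$ for all $k$ in a subgroup of finite index in $\mathbb Z$. So for $\xi\in\mathfrak h$ the twist flow along $\gamma$ in the direction $\xi$ stays in $Y$. By Goldman's formula \cite{Gol}, the symplectic pairing of its velocity with $v$ is $\pm B(\xi,v(\gamma))$. Thus $\pr_Av(\gamma)$ is orthogonal to $\mathfrak h$, and the claim follows.

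\smallskip
The triple $(\sigma,u,v)$ is a homomorphism from $\Gamma$ to the perfect group $H=G\ltimes(\g\oplus\g)$. Multiply $B(\pr_AU,\pr_AV)$ by a high power of the discriminant of $A$. This gives a regular function $P(A,U,V)$ on $H$, depending only on $G$, that vanishes when $A$ is not regular semisimple. By the claim and Corollary \ref{ident}, $P$ vanishes on the Zariski closure $H'$ of the image of $(\sigma,u,v)$.

The group $H'$ maps onto $G$, and its intersection with $\g\oplus\g$ is a submodule. Suppose that this submodule is proper. Then it is killed by a non-zero map $(U,V)\mapsto aU+bV$, and so $au+bv$ extends to an algebraic cocycle on $G$. Such a cocycle is a coboundary. We may then choose the cocycles so that $v=cu$ with $c\neq0$, and the same reasoning shows that $(\sigma,u)$ is Zariski dense in $G\ltimes\g$.

In either case there is $c\neq0$ such that $H'$ contains $(A,U,cU)$ for all $A$ and $U$. Since $B$ is non-degenerate on a Cartan subalgebra, $P$ does not vanish on all these points. This is a contradiction.
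\end{proof}

\subsection{Step 3: Open sets of definite measure}

\begin{prop}\label{cones}
For each $M$ there are $s_1\geq1$ and finitely many non-empty open cones $W_j\subset\ML$ with the following property. If $\sigma:\Gamma\to G$ has size $s\geq s_1$ and $D(\sigma)\geq e^{-Ms}$, then $\mathcal O_\sigma$ contains one of the $W_j$.
\end{prop}

We first encode the required general position in one polynomial. Take $\mathcal C$ from Corollary \ref{lengths}. For $\gamma\in\mathcal C$, take $W_\gamma$, $H_\gamma$ and $r_\gamma$ from Lemma \ref{code}, and let $\mathcal H_\gamma$ be the finite set of tuples $(h_0,\dots,h_r)$ in $H_\gamma$ with $0\leq r\leq r_\gamma$.

For each simple root $\alpha$, fix an irreducible representation $V_\alpha$ of $G$ whose highest weight is a positive multiple of the fundamental weight of $\alpha$. Let $\Xi$ be the finite set of characters consisting of the roots, and of all non-zero sums of at most $\max_\gamma r_\gamma|\mathcal H_\gamma|$ differences of weights of some $V_\alpha$. It is invariant under the Weyl group. So
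\[
\Delta(A)=\prod_{\theta\in\Xi}(\theta(A)-1)
\]
defines a regular class function on $G$, which is non-zero only at regular semisimple elements.

If $A$ is regular semisimple, its maximal torus determines lines of extreme weight in $V_\alpha$. Choose vectors $e_\omega$ spanning them, and let $e_\omega^*$ be the dual functionals that vanish on the other weight spaces. Put
\[
\Theta(A,h)=\prod_\alpha\ \prod_{\omega,\omega'\text{ extreme}}\langle e_\omega^*,he_{\omega'}\rangle .
\]
This does not depend on the choices, and it is a regular function where $A$ is regular semisimple. Hence $\Delta^k\Theta$ is regular on $G\times G$ for some $k$. We define a regular function on $\mathfrak X$ by
\[
F(\sigma)=\prod_{\gamma\in\mathcal C}\ \Delta(\sigma(\gamma))\prod_{h\in H_\gamma}(\Delta^k\Theta)(\sigma(\gamma),\sigma(h)).
\]

\begin{lem}\label{nonzero}
If $g\geq3$, then $F$ does not vanish identically on any component of $\mathfrak X$.
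\end{lem}

\begin{proof}
The irreducible components of $\Hom(\Gamma,G)$ are distinguished by the obstruction to lifting to the universal cover $\widetilde G$ \cite{LS}. By irreducibility, it suffices to find in each component one point where $\Delta(\sigma(\gamma))\neq0$, and one where $\sigma(\gamma)$ is regular semisimple and $\Theta(\sigma(\gamma),\sigma(h))\neq0$.

Choose a one-holed torus disjoint from $\gamma$ and from the arc of Lemma \ref{code}(a), and let $S'$ be its complement. Every element of $\widetilde G$ is a commutator \cite{Ree}. So every representation of the free group $\pi_1(S')$ extends to a point of each component. Since $\gamma$ belongs to a free basis of $\pi_1(S')$, its image can be prescribed, and this gives the first point.

For the second, take on $\pi_1(S')$ the Fuchsian representation of $X_*$, composed with the principal homomorphism $\mathrm{PSL}(2,\C)\to G$. The image of $\gamma$ is regular semisimple. Diagonalize $\gamma$ in $\SL(2,\mathbb R)$. Since $\tilde\gamma$ and $h\tilde\gamma$ have disjoint closures, the product of the four entries of $h$ is positive. After multiplying $h$ on both sides by elements of the normalizer of the complex diagonal torus, we may therefore assume that all its entries are positive. Its image in $G$ is then totally positive \cite{Lus}, so all its generalized minors are non-zero \cite{FZ}. The factors of $\Theta$ are powers of these minors.
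\end{proof}

\begin{proof}[Proof of Proposition \ref{cones}]
In this proof the constants depend on $M$, but not on $\sigma$ or on the twisting exponent $m$ below. We assume throughout that $s$ is large.

\smallskip
\textit{General position.} Let $Z\subset\mathfrak X$ be the set of common zeroes of the functions $\sigma\mapsto F(\sigma\circ\phi)$, for $\phi\in\Mod$. It is cut out by finitely many of them, say those of $\phi_1,\dots,\phi_N$. Each irreducible component of $Z$ is invariant under a subgroup of finite index. By Proposition \ref{subvar} and Lemma \ref{nonzero}, the set $Z_0=Z\cap\{D\neq0\}$ is finite.

For each word $w$ in \eqref{bochi}, put $P_w(\sigma)=\prod_{\sigma'\in Z_0}(\tr\sigma(w)-\tr\sigma'(w))$. The product of $P_w$ with any of the determinants defining $D$ vanishes on $Z$. By the Nullstellensatz, a power of this product lies in the ideal generated by the $F(\sigma\circ\phi_i)$. For large $s$, \eqref{bochi} shows that $|P_w(\sigma)|\geq1$ for some $w$. It follows that $|F(\sigma\circ\phi_i)|\geq e^{-Cs}$ for some $i$.

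The sizes of $\sigma$ and $\sigma\circ\phi_i$ are comparable. So we may replace $\sigma$ by $\sigma\circ\phi_i$, and translate the resulting cone by $\phi_i$ at the end. We also conjugate $\sigma$ in $G$ so that the generators have norm at most $e^{Cs}$.

By Corollary \ref{lengths} there is $\gamma\in\mathcal C$ with $\ell_\sigma(\gamma)\geq cs$. Put $A=\sigma(\gamma)$. Order the roots so that $|\theta(A)|\geq1$ for all positive roots $\theta$. Then $|\alpha(A)|\geq e^{cs}$ for some simple root $\alpha$. From now on we work in $V_\alpha$, and write $h$ for $\sigma(h)$.

Each factor of $F$ is at most $e^{Cs}$ in modulus, so each is also at least $e^{-Cs}$. In the same way $|\theta(A)-1|\geq e^{-Cs}$ for all $\theta\in\Xi$. By Lagrange interpolation, the projections onto the weight spaces of $A$ then have norm at most $e^{Cs}$, in each of the chosen representations. Take the $e_\omega$ to be unit vectors. Then all the factors of $\Theta(A,h)$, for $h\in H_\gamma$, have modulus between $e^{-Cs}$ and $e^{Cs}$.

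\smallskip
\textit{The choice of a twist.} Let $\omega_+$ and $\omega_-$ be the highest and lowest weights. Write $e_+$ and $e_+^*$ for the vector and functional of $\omega_+$, and $\Pi$ for the corresponding projection. Every other weight differs from $\omega_+-\alpha$ by a sum of negative roots, possibly empty. So
\[
A^m=\omega_+(A)^m(\Pi+R_m),\qquad\Pi R_m=0,\qquad\|R_m\|\leq e^{(C-cm)s}.
\]
The inverse $A^{-1}$ need not have a dominant eigenvalue in $V_\alpha$, and for this reason $m$ must be chosen with care. Put $A'=\omega_-(A)A^{-1}$. Its eigenvalues have modulus at most one, so $\|A'^m\|\leq e^{Cs}$ for all $m\geq1$. For $\mathbf h=(h_0,\dots,h_r)\in\mathcal H_\gamma$ put
\[
M_{\mathbf h}(m)=h_0A'^mh_1\cdots A'^mh_r,\qquad
b_{\mathbf h}(m)=\langle e_+^*,M_{\mathbf h}(m)e_+\rangle .
\]
Expanding each $A'^m$ over the weight spaces gives
\[
b(m):=\prod_{\mathbf h}b_{\mathbf h}(m)=b_0+\sum_{\theta\in\Xi'}b_\theta\,\theta(A)^m ,
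\]
where $\Xi'\subset\Xi$ and $|\theta(A)|\leq1$ on $\Xi'$. The trivial character arises only by choosing the lowest weight in every factor. So $b_0$ is a product of boundedly many factors of the $\Theta(A,h)$, and $|b_0|\geq e^{-Cs}$.

Let $\mathsf S$ be the shift $m\mapsto m+1$. The operator $\prod_{\Xi'}(\mathsf S-\theta(A))$ has bounded coefficients, and it sends $b$ to the constant $b_0\prod_{\Xi'}(1-\theta(A))$. Hence, among any $|\Xi|+1$ consecutive values of $m$, there is one with $|b(m)|\geq e^{-Cs}$. For this value, each $|b_{\mathbf h}(m)|$ is at least $e^{-Cs}$.

We can therefore fix $C_1$, and then $m_0$, so that the following holds with $\Omega=e^{C_1s}\geq10$. There is $m\in[m_0,m_0+|\Xi|]$ such that, for all $\mathbf h$,
\[
\|e_+^*\|\leq\Omega,\qquad\|M_{\mathbf h}(m)\|\leq\Omega,\qquad
|b_{\mathbf h}(m)|\geq\Omega^{-1},\qquad\|R_m\|\leq\Omega^{-7}.
\]

\smallskip
\textit{An invariant cone.} Put $N_{\mathbf h}=(\Pi+R_m)M_{\mathbf h}(m)$. If $\|v\|\leq\Omega^{-4}$, the bounds above give
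\[
N_{\mathbf h}(e_++v)=a(e_++v'),\qquad|a|\geq(2\Omega)^{-1},\qquad\|v'\|\leq4\Omega^{-5}\leq\Omega^{-4}.
\]
So any product of $k$ matrices $N_{\mathbf h}$ has norm at least $\frac12(2\Omega)^{-k}$. On the other hand, $N_{\mathbf h}$ has norm at most $2\Omega^2$ and is within $\Omega^{-6}$ of a matrix of rank one. Thus $\|\wedge^2N_{\mathbf h}\|\leq2\Omega^{-4}$, and the product satisfies
\[
\sigma_1/\sigma_2\geq\tfrac14(\Omega^2/8)^k .
\]
By Lemma \ref{code}(b), the holonomy along a leaf segment of a lamination in $T_\gamma^mW_\gamma$ is a scalar multiple of such a product, up to bounded factors at the two ends. The number $k$ is comparable to the length of the segment. Hence $T_\gamma^mW_\gamma\subset\mathcal O_\sigma$. There are only finitely many possibilities for $\phi_i$, $\gamma$ and $m$.
\end{proof}

\subsection{Step 4: Growth of the energy}

We return to the given representation $\rho$, which is unbounded and Zariski dense in $G$. We regard $U=\log E_\rho$ as a function on $\Q$, and write $\dot U$ for its derivative along $g_t$. Thus $|\dot U|\leq2$.

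For a function $u$ on $\T$ and $q\in\Q$, let $\osc_L(u,q)$ be the oscillation of $u$ on $\{g_tq:|t|\leq L\}$.

\begin{lem}\label{oscil}
Let $c_0>0$, and let $K\subset\Q$ be a compact set all of whose vertical laminations are maximal and uniquely ergodic. Then there are $L,\eta>0$ and a bounded set $B\subset\Q$ such that
\[
\m_\nu\{q\in B:\osc_L(\log E_\sigma,q)>\eta\}\geq\eta
\]
whenever $(\lambda,\nu)\in K$ and $\sigma$ is semisimple with $s(\sigma)\geq c_0$.
\end{lem}

\begin{proof}
The functions $\log E_\sigma-\log E_\sigma(X_*)$ are $2$-Lipschitz, so their closure $\mathcal U$ is compact for locally uniform convergence. We claim that $\mathcal U$ contains no constant function.

Consider a convergent sequence of these functions. If the sizes are bounded, the energies subconverge to some $E_{\sigma'}$. Here $\sigma'$ is not unitary by \eqref{size}, and Lemma \ref{nonconst} applies. If the sizes are unbounded, then Corollary \ref{lengths}, \eqref{ext} and \eqref{size} show that the limit is at least $-\log\Ext_X(\gamma)-C$ for some $\gamma\in\mathcal C$. This proves the claim.

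Now fix $u\in\mathcal U$ and a vertical lamination $\nu$ of $K$. The geodesics through the points $(\lambda',\nu)\in\Q$ cover $\T$ \cite{HM}, and any two of them are asymptotic in backward time \cite{Mas80}. Since $u$ is Lipschitz and not constant, it cannot be constant on each of them. So $\osc_L(u,(\lambda',\nu))>0$ for some $\lambda'$ and $L$. A positive lower bound persists under small changes of $u$, $\lambda'$ and $\nu$. The lemma follows from the compactness of $\mathcal U\times K$.
\end{proof}

\begin{prop}\label{drift}
If $A\subset\Q$ is bounded and $\m(A)>0$, then
\[
\liminf_{T\to\infty}\frac1T\int_AU(g_Tq)\,d\m>0 .
\]
\end{prop}

\begin{proof}
By Lemma \ref{levi}, $e^{-U}$ is superharmonic on every \Te disk. Enlarge $A$ to a bounded set invariant under rotations, and apply the mean value inequality. This shows that $\int_Ae^{-U(g_tq)}\,d\m$ is bounded independently of $t$.

Choose $K$ as in Lemma \ref{oscil} so that \eqref{tight} holds with $\delta=\m(A)/4$. Put $\Lambda=\{\phi:s(\rho\circ\phi)\geq c_0\}$. If $c_0$ is small, then \eqref{size} and Markov's inequality show that $g_tq\in\Lambda\cdot K$ on at least half of $A$, for every $t$. Apply Lemma \ref{hopf}, taking for $B_\phi$ the set in Lemma \ref{oscil} for $\sigma=\rho\circ\phi$. For all large $t$, we find that $\osc_L(U,g_tq)>\eta$ on a subset of $A$ of measure at least $c$. By the Cauchy--Schwarz inequality, there is then $a>0$ such that, for large $T$,
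\begin{equation}\label{var}
\int_0^T\!\!\int_A\dot U(g_tq)^2\,d\m\,dt\geq aT .
\end{equation}

Let $n_r$ be the shear $(x,y)\mapsto(x,y+rx)$. The surfaces of $g_tn_rq$ form the \Te disk of $q$, with conformal parameter $r+ie^{-2t}$. On it, the superharmonicity of $e^{-U}$ says that the Laplacian of $U$ is at least $|\nabla U|^2$. In these coordinates we get
\[
U_{tt}+2U_t+4e^{-4t}U_{rr}\geq U_t^2,\qquad|U_r|\leq e^{2t},
\]
where the second inequality is the Lipschitz bound.

Choose $f\geq0$ with compact support and $\|f-1_A\|_{L^1}\leq\epsilon$, such that $f$ and its derivative along $n_r$ are bounded. Put $J(t)=\int f(q)\,U(g_tq)\,d\m$. Since $n_r$ preserves $\m$, an integration by parts shows that $\int f\,U_{rr}\,d\m=O(e^{2t})$. Hence
\[
J''(t)+2J'(t)\geq\int_A\dot U(g_tq)^2\,d\m-4\epsilon-O(e^{-2t}).
\]
As $J'$ is bounded, \eqref{var} gives $2J(T)\geq(a-4\epsilon)T-O(1)$. Finally,
\[
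\int_AU(g_Tq)\,d\m\geq J(T)-2\epsilon T-O(1),
\]
and it suffices to take $\epsilon<a/8$.
\end{proof}

\subsection{Step 5: The exceptional set is null}

Suppose that the complement of $\mathcal O_\rho$ has positive Thurston measure. Then there is a bounded set $A\subset\Q$ of positive measure whose horizontal laminations all lie outside $\mathcal O_\rho$. We rescale $\m$ so that $\m(A)=1$. By Proposition \ref{drift} there is $a>0$ such that, for large $T$,
\begin{equation}\label{lower}
\int_AU(g_Tq)\,d\m\geq aT .
\end{equation}

Let $C_0$ be the constant of Lemma \ref{change}. Choose a compact $K\supset A$ so that \eqref{tight} holds with $(4C_0+6)\delta\leq a/4$. Let $r$ be the largest distance from $X_*$ to a surface of $K$.

For $q\in A$, let $0=t_0<t_1<\cdots$ be the integer times at which $g_tq\in\Mod\cdot K$. Choose $\phi_k$, measurably in $q$, with $g_{t_k}q\in\phi_kK$ and $\phi_0=1$. Put
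\[
\rho_k=\rho\circ\phi_k,\qquad x_k=1+s(\rho_k),\qquad d_k=t_{k+1}-t_k+2r .
\]
Then $\phi_k^{-1}\phi_{k+1}$ moves $X_*$ by at most $d_k$. We bound the degeneration accumulated up to time $t_k$ by the sequence
\[
y_0=x_0+\log^+(1/D(\rho)),\qquad y_{k+1}=y_k+e^{C_0d_k}x_k .
\]
By Lemma \ref{change},
\begin{equation}\label{acc}
y_k\geq\max\{k,\ x_k,\ \log(1/D(\rho_k))\}.
\end{equation}
Choose $M$ with $2e^{C_0(4r+2)}\leq aM/4$, and call $t_k$ \emph{good} if $y_k\leq Mx_k$. For an integer $T$, let $N_T(q)$ be the number of good times in $[0,T]$. Let $N'_T(q)$ be the number of integer times in $[0,T]$ at which $g_tq\notin\Mod\cdot K$.

\smallskip
\textit{Good times are frequent.} We always have
\[
\log(y_{k+1}/y_k)\leq\min\{(C_0+1)d_k,\ e^{C_0d_k}x_k/y_k\}.
\]
If $t_{k+1}-t_k\geq2r+2$, then $d_k\leq2(t_{k+1}-t_k-1)$. So the steps of this kind before time $T$ contribute at most $2(C_0+1)N'_T$ in total. For any other step $d_k\leq4r+2$. Such a step contributes at most a constant if $t_k$ is good, and at most $a/8$ if it is not.

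Let $t_k$ be the last of our times in $[0,T]$. Then $T-t_k\leq N'_T$, so \eqref{size} and \eqref{acc} give $U(g_Tq)\leq2\log y_k+2N'_T+C$. Adding up the steps,
\[
U(g_Tq)\leq C+(4C_0+6)N'_T+\tfrac14aT+CN_T .
\]
We have $\int_AN'_T\,d\m\leq\delta T$. Comparing with \eqref{lower}, we conclude that for large $T$
\begin{equation}\label{many}
\int_AN_T\,d\m\geq cT .
\end{equation}

\smallskip
\textit{Good times are rare.} Take $s_1$ and the cones $W_j$ from Proposition \ref{cones}, applied with the constant $2M$. Put $\Lambda_j=\{\phi:\phi W_j\subset\mathcal O_\rho\}$. Suppose that $t_k$ is good and $k\geq M(1+s_1)$. Then \eqref{acc} gives $s(\rho_k)\geq s_1$ and $\log(1/D(\rho_k))\leq2Ms(\rho_k)$. Hence $\phi_k\in\Lambda_j$ for some $j$.

For any $\nu\neq0$, the laminations that fill $S$ together with $\nu$ are dense in $\ML$. By the compactness of $K$, there is therefore a bounded set $B_j\subset\Q$, with horizontal laminations in $W_j$, such that $\m_\nu(B_j)$ is bounded below over the vertical laminations $\nu$ of $K$. If $\phi\in\Lambda_j$, the horizontal laminations of $\phi B_j$ lie in $\mathcal O_\rho$, so $\phi B_j$ is disjoint from $g_tA$. Lemma \ref{hopf} now gives
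\[
\m\{q\in A:g_tq\in\Lambda_j\cdot K\}\longrightarrow0\quad\text{as }t\to\infty .
\]
Summing over $j$ and over the integer times, we obtain $\int_AN_T\,d\m=o(T)$.

This contradicts \eqref{many}. So the open set $\mathcal O_\rho$ has full measure, and Theorem \ref{thm2} is proved.

\end{document}
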